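\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\SW}{\mathcal{SW}_{\varepsilon}}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\FF}{\mathfrak F}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{The Seiberg-Witten Flow, Mean Curvature Flow and Monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} We study the Seiberg-Witten flow on a closed 4-manifold, perturbed by a large multiple of a self-dual harmonic form. As the perturbation grows, the flow converges, away from the zeros of the form, to a weighted integral Brakke flow. On a symplectic manifold we prove that critical points concentrating on a regular embedded pseudoholomorphic curve are monopoles. This gives conditions on the initial data, uniform in the perturbation, which decide whether the flow converges to a monopole.

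\section{Introduction}

The Seiberg-Witten equations \cite{W} have been a principal tool in four-dimensional topology since 1994. Taubes \cite{T1,T2} showed that on a symplectic manifold, after perturbation by a large multiple of the symplectic form, their solutions correspond to pseudoholomorphic curves. He extended one direction of this correspondence to harmonic forms with zeros \cite{T3}.

The solutions, called monopoles, are the zeros of a nonnegative functional, whose variational theory was begun by Jost, Peng and Wang \cite{JPW}. Hong and Schabrun \cite{HS} proved that its gradient flow exists for all time and converges to a critical point. With Donaldson's heat flow \cite{D} in mind, they asked how the flow can be used to find monopoles, and when its limit is one. They showed that it is for data in an unquantified Sobolev neighbourhood of a given monopole. For holomorphic data on a K\"ahler manifold one also has the vortex flow \cite{Ho}. Here we take up these questions in Taubes's regime, with no integrability assumption.

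Let $(M,g)$ be a closed connected oriented Riemannian 4-manifold and $\omega\neq0$ a self-dual harmonic 2-form. Put $m=|\omega|/\sqrt2$ and $\Omega=\{m>0\}$, where $|\omega|^2=\sum_{j<k}\omega_{jk}^2$. All inner products are real. Fix a spin$^c$ structure with spinor bundles $S_0^\pm$ and a spin$^c$ connection $\nabla^0$. Let $E$ be a Hermitian line bundle and $S^\pm=S_0^\pm\otimes E$. A unitary connection $A=A_0-ia$ on $E$, with curvature $-iF$, determines $\nabla_A$ and the Dirac operator $D_A$. On $S^+$,
\[
D_A^*D_A=\nabla_A^*\nabla_A+\mathcal R-\widehat{F^+}.
\]
Here $\mathcal R$ is a fixed endomorphism, and $\hat\eta$ is Clifford multiplication by $\eta\in\Lambda^+$, normalized to be Hermitian with eigenvalues $\pm\sqrt2|\eta|$. Define $\tau(\varphi)\in\Lambda^+$ by $\ip{\tau(\varphi)}{\eta}=\ip{\hat\eta\varphi}{\varphi}$. For $\e>0$ set
\[
\FF(\varphi,A)=\Big(D_A\varphi,\ \sqrt2\Big(\e F^+-\frac{\omega-\tau(\varphi)}{4\e}\Big)\Big),\qquad \SW=\int_M|\FF|^2 .
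\]
Monopoles are the zeros of $\FF$, and Taubes's parameter $r$ is a multiple of $\e^{-2}$. The Weitzenb\"ock formula gives
\begin{equation}\label{energy}
\SW=\int_M|\nabla_A\varphi|^2+\ip{\mathcal R\varphi}{\varphi}+\e^2|F|^2+\frac{|\omega-\tau(\varphi)|^2}{8\e^2}+\int_M F\wedge(\e^2F-\omega),
\end{equation}
and the last integral is topological. The Seiberg-Witten flow is
\begin{align}
\partial_t\varphi&=-\nabla_A^*\nabla_A\varphi-\mathcal R\varphi+\frac{1}{4\e^2}(\hat\omega-2|\varphi|^2)\varphi,\label{flow1}\\
\partial_ta&=-d^*F+\e^{-2}\ip{\nabla_A\varphi}{i\varphi}.\label{flow2}
\end{align}
After multiplying $\varphi$ by $\sqrt2/\e$, this is the gradient flow of the perturbed functional in \cite[Section 6]{HS}. By that paper, for smooth data it exists for all time and converges smoothly, up to gauge, to a critical point.

To describe its limit as $\e\to0$ we use the abelian Higgs model. For a section $u$ of a line bundle with a connection $\nabla$ of curvature $-iF$, put
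\[
h=\frac{1-|u|^2}{2\e^2},\qquad e=|\nabla u|^2+\e^2|F|^2+\e^2h^2,\qquad
\Gamma(\eta)=\frac1{2\pi}\int\big(F+d\ip{\nabla u}{iu}\big)\wedge\eta .
\]
The closed 2-current $\Gamma$ is the \emph{vorticity}. Over $\Omega$, write $\varphi=(\alpha,\beta)$ according to the eigenvalues $2m$ and $-2m$ of $\hat\omega$, and let $\nabla$ be the diagonal part of $\nabla_A$. We apply these definitions to $u=\alpha/\sqrt m$ and the metric $\tilde g=mg$.

\begin{theorem}\label{main1}
Let $\e_n\to0$, and let $(\varphi_n,A_n)$ be solutions of (\ref{flow1})-(\ref{flow2}) with $\e=\e_n$ and bounded initial energy. Along a subsequence, for every $t>0$, the measures $\frac1{2\pi}e\,dV_{\tilde g}$ converge on $\Omega$ to a Radon measure $\mu_t$. The vorticities converge to closed currents $\Gamma_t$, continuous in $t$, with $\|\Gamma_t\|\le\mu_t$. For almost every $t$, $\mu_t$ is the weight of an integral 2-varifold in $(\Omega,\tilde g)$ with mean curvature $H\in L^2_{loc}(\mu_t)$. Moreover, in the metric $\tilde g$,
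\begin{equation}\label{brakke}
\int\chi\,d\mu_t\,\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\partial_t\chi+m\ip{\nabla\chi}{H}-m\chi|H|^2\big)\,d\mu_t\,dt
\end{equation}
for $0<t_1<t_2$ and all $\chi\in C_c^\infty(\Omega\times(0,\infty))$ with $\chi\ge0$. If the $(\varphi_n,A_n)$ are critical points, then $H=0$.
\end{theorem}

Inequality (\ref{brakke}) is Brakke's formulation of motion with velocity $H_g-\nabla^\perp\log|\omega|$ in the metric $g$. For the abelian Higgs model itself, the corresponding theorems are due to Pigati and Stern \cite{PS} and to Parise, Pigati and Stern \cite{PPS2}, following Ilmanen \cite{I}. We use their stress-energy tensor and discrepancy. In place of a parabolic monotonicity formula we argue on time slices, as R\"oger and Sch\"atzle \cite{RS} did for the Allen-Cahn equation. This makes the proof local, so that $\omega$ may have zeros.

Now let $\omega$ be symplectic and $g=\omega(\cdot,J\cdot)$, so that $m=1$. Following Taubes, take the canonical spin$^c$ structure $S_0^+=\mathbb Cu_0\oplus K_M^{-1}$ and the connection with $\ip{\nabla^0u_0}{iu_0}=0$. The \emph{excess} of an integral 2-cycle is $\Exc(\Gamma)=\mathbf M(\Gamma)-\Gamma(\omega)\geq0$, where $\mathbf M$ is the mass. Let $\mathcal M$ be the compact set of integral cycles dual to $c_1(E)$ with zero excess. These are the $J$-holomorphic curves with multiplicities \cite{RT}. We measure the distance $d$ between currents in the norm dual to $C^1$.

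An embedded $J$-holomorphic curve $\Sigma$, taken with multiplicity one, is \emph{regular} if its normal Cauchy-Riemann operator is onto. Equivalently, every antilinear bundle map $T\Sigma\to N\Sigma$ is the normal part of $(\mathcal L_XJ)|_{T\Sigma}$ for some vector field $X$. We allow $\Sigma$ to be disconnected or empty.

\begin{theorem}\label{main2}
Let $\mathcal K$ be an open and closed subset of $\mathcal M$ consisting of regular embedded curves. There are $\delta,\e_0>0$ such that, for every $\e<\e_0$, the flow converges to a monopole whenever the initial data satisfy
\[
\SW\le\delta,\qquad d(\Gamma,\mathcal K)\le\delta .
\]
If $\mathcal K\ne\emptyset$, such data exist for all small $\e$. If $\mathcal K=\mathcal M$, the second condition can be omitted.
\end{theorem}

For example, $\mathcal K$ may be any single regular embedded curve of index zero, which is isolated in $\mathcal M$ by Allard's regularity theorem. One may take $\mathcal K=\mathcal M$ when $E$ is trivial, or for the class of a line in $\mathbb{CP}^2$ with any compatible $J$ \cite{G,HLS}. The existence of monopoles near such curves is due to Taubes \cite{T2}, who used gluing. Theorem \ref{main2} produces them by the heat flow, but its main point is that $\delta$ does not depend on $\e$. The vortices have width $\e$, so the initial data may be far from every monopole on that scale.

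The key step is Lemma \ref{rigid}, which says that a critical point concentrating on a regular embedded curve solves the first order equations exactly. It rests on a H\"older estimate which is linear in $\sup|\FF|$, however small that quantity may be. We prove it by Simon's scaling method \cite{S2}, using the classification of entire solutions by De Philippis, Halavati and Pigati \cite{DHP}. For related regularity theory see \cite{NW}. For stable abelian Higgs fields on $\R^4$, the first order equations were derived by Badran \cite{B}.

Together, the two theorems identify the limit for data of large energy.

\begin{theorem}\label{main3}
Let $\Sigma_t$, $t\ge0$, be a smooth mean curvature flow of closed embedded oriented surfaces dual to $c_1(E)$, converging smoothly to an embedded strictly stable minimal surface $\Sigma_\infty$. If $\Sigma_\infty$ is $J$-holomorphic, assume that it is regular. Take any initial data with $\Gamma\to\Sigma_0$ and $\SW\to2\pi\Exc(\Sigma_0)$ as $\e\to0$. Then the vorticity of the limit of the Seiberg-Witten flow tends to $\Sigma_\infty$. For small $\e$, this limit is a monopole if and only if $\Sigma_\infty$, with its orientation, is $J$-holomorphic.
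\end{theorem}

Such initial data always exist. Strictly stable surfaces which are not holomorphic are a real obstruction, even when $E$ is trivial and $(u_0,d)$ is a monopole.

\begin{corollary}\label{cor}
Every closed symplectic 4-manifold has a compatible metric with the following property. For $E$ trivial and all small $\e$, there is a nonempty open set of initial data for which the flow converges to an irreducible critical point that is not a monopole.
\end{corollary}

The negative statements use the $\Gamma$-convergence theorem of \cite{PPS1} and the trapping argument of Kohn and Sternberg \cite{KS}. Our results do not cover the unperturbed flow or the behaviour on the zero set of $\omega$, and Theorem \ref{main2} does not cover singular or multiple curves.

Section 2 contains the basic estimates. In Section 3 we study energy concentration at a fixed time, and in Section 4 we prove Theorem \ref{main1}. Section 5 treats critical points near a holomorphic curve. The remaining results are proved in Section 6.

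\section{Preliminary estimates}

Let $(\varphi,A)$ solve (\ref{flow1})-(\ref{flow2}) with initial energy at most $\Lambda$, and let $\e$ be small. Constants may depend on $\Lambda$, the fixed geometric data, and a compact subset of $\Omega\times(0,\infty)$, but not on $\e$. We write $\Delta=d^*d$ on functions. By (\ref{energy}) and the energy identity,
\begin{equation}\label{bound}
\sup_t\int_M\Big(|\nabla_A\varphi|^2+\e^2|F|^2+\frac{|\omega-\tau(\varphi)|^2}{\e^2}\Big)+\int_0^\infty\!\!\int_M\big(|\partial_t\varphi|^2+\e^2|\partial_ta|^2\big)\le C.
\end{equation}
On $\Omega$ put $h_\varphi=(m-|\varphi|^2)/2\e^2$, so that $\frac18|\omega-\tau(\varphi)|^2=\e^4h_\varphi^2+m|\beta|^2$. We have $\nabla_A=\nabla+B$ with $B$ fixed and off-diagonal. Hence, for a fixed real function $V$,
\begin{align}
(\partial_t+\nabla^*\nabla)\alpha&=(h_\varphi+V)\alpha+O(|\nabla\beta|+|\beta|),\label{alpha}\\
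(\partial_t+\nabla^*\nabla)\beta&=-\frac{m+|\varphi|^2}{2\e^2}\beta+O(|\nabla\alpha|+|\varphi|).\label{beta}
\end{align}

\begin{lemma}\label{pointwise}
The following hold on each compact set $Q\subset\Omega\times(0,\infty)$.
\begin{enumerate}
\item[(i)] $\e(|F|-h_\varphi)_+$ is at most $C\e^{-1/2}$, and is bounded in $L^8$ on time slices.
\item[(ii)] $\e^k|\nabla^k\varphi|+\e^{k+2}|\nabla^kF|\le C_k$ for all $k\ge0$.
\item[(iii)] $|\beta|\le C\e$ and $\int_Q(|\nabla\beta|^2+\e^{-2}|\beta|^2)\le C\e^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On all of $M$,
\begin{equation}\label{modulus}
(\partial_t+\Delta)|\varphi|^2\le-2|\nabla_A\varphi|^2+\e^{-2}(C-|\varphi|^2)|\varphi|^2,
\end{equation}
so $|\varphi|^2\le C+\e^2/t$ by the maximum principle. Let $L=\partial_t+\Delta+\e^{-2}|\varphi|^2$. Since $\hat\omega\le2m$, equation (\ref{flow1}) gives $\e^2Lh_\varphi\ge|\nabla_A\varphi|^2-C$. Next,
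\[
d\ip{\nabla_A\varphi}{i\varphi}=\psi-|\varphi|^2F+O(|\varphi|^2),\qquad \psi_{jk}=2\ip{i\nabla_{A,j}\varphi}{\nabla_{A,k}\varphi},
\]
and $|\psi|\le|\nabla_A\varphi|^2$. So (\ref{flow2}) and the Bochner formula give $\e^2L|F|\le|\nabla_A\varphi|^2+C+C\e^2|F|$ weakly. As $1\le C(|\varphi|^2+\e^2|h_\varphi|)$, a large constant $c_0$ satisfies
\[
L(|F|-h_\varphi-c_0)\le C(|F|+|h_\varphi|).
\]
Thus $\zeta=\e(|F|-h_\varphi-c_0)_+$ and $k=\e(|F|+|h_\varphi|)$ satisfy
\[
(\partial_t+\Delta)\zeta\le Ck,\qquad \zeta\le k\le\zeta+C/\e ,
\]
and $k$ is bounded in $L^\infty_tL^2_x$ by (\ref{bound}). The local maximum estimate for $\partial_t+\Delta-C$ first gives $\zeta\le C/\e$. Hence $\|k\|_{L^4}\le C\e^{-1/2}$ on time slices. Now apply Duhamel's formula to $\zeta$ times a cutoff. The terms containing derivatives of the cutoff are bounded in the interior by $C\|\zeta\|_{L^1}$. The heat semigroup has norm $O(t^{-3/4})$ from $L^2$ to $L^8$ and $O(t^{-1/2})$ from $L^4$ to $L^\infty$. This proves (i).

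In the variables $x/\e$, $t/\e^2$, both $\varphi$ and $F$ are now bounded, and (\ref{modulus}) bounds the local space-time integrals of $|\nabla_A\varphi|^2$. The Bochner inequalities and Moser iteration of \cite[Lemma 4.1 and Corollary 4.5]{HS} then give (ii).

By (ii) and (\ref{beta}), $(\partial_t+\Delta+c\e^{-2})|\beta|\le C/\e$. Comparison with an exponential barrier gives $|\beta|\le C\e$. Finally, pair (\ref{beta}) with $\chi^2\beta$ for a cutoff $\chi$. Young's inequality bounds the source by a small multiple of $\e^{-2}|\beta|^2$ plus $C\e^2(|\nabla\alpha|^2+1)$. After absorption, the cutoff terms are $O(\e^2)$. This proves (iii).
\end{proof}

One half of the gradient of $\int e$ in the variables $(u,\e a)$ is
\[
\G=\big(\nabla^*\nabla u-hu,\ \e d^*F-\e^{-1}\ip{\nabla u}{iu}\big).
\]
In the next lemma and in Sections 3 and 4, $F$ is the curvature of the line bundle containing $u$. On $\Omega$ it differs from the earlier $F$ by a fixed smooth form.

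\begin{lemma}\label{reduction}
Let $u=\alpha/\sqrt m$ and $b=(\partial_tu,\e\partial_ta)$, and use the metric $\tilde g$. There is a fixed smooth function $V'$ on $\Omega$ such that
\[
b=-m\G+(V'u,0)+f,\qquad\|f\|_{L^2(Q)}\le C\e .
\]
On the time slices of $Q$, $\int e$ is bounded and (i), (ii) of Lemma \ref{pointwise} hold with $u,h$ in place of $\varphi,h_\varphi$.
\end{lemma}

\begin{proof}
We have $h_\varphi=mh-|\beta|^2/2\e^2$, $|F|_{\tilde g}=|F|_g/m$, and
\[
\ip{\nabla_A\varphi}{i\varphi}=m\ip{\nabla u}{iu}+O(|\beta||\nabla\beta|+|\beta|).
\]
Also $m^{-1}\nabla^*(m\nabla u)$ and $d^*F$, computed with $g$, are $m$ times $\nabla^*\nabla u$ and $d^*F$ computed with $\tilde g$. Substituting in (\ref{alpha}) and (\ref{flow2}) gives the equation, with $V'=V-\Delta\sqrt m/\sqrt m$ and $|f|\le C(|\nabla\beta|+|\beta|/\e+\e)$. The bounds follow from (\ref{bound}) and Lemma \ref{pointwise}.
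\end{proof}

\section{Energy Concentration}

This section concerns pairs $(u,\nabla)$ on an open Riemannian 4-manifold. We usually omit the index of a sequence, and we allow the metric to vary in a smoothly convergent sequence. A sequence with $\e\to0$ is \emph{admissible} if, on compact sets,
\begin{itemize}
\item $\int(e+|\G|^2)\le C$ and $\e^k|\nabla^ku|+\e^{k+2}|\nabla^kF|\le C_k$;
\item $\xi=\e(|F|-h)_+$ is bounded in $L^8$, and $\e\xi\to0$ uniformly.
\end{itemize}
The \emph{core} is $K=\{|u|^2\le3/4\}$. For a vector field $X$ put $v_X=(\nabla_Xu,\e\iota_XF)$, and define
\[
T(X,Y)=e\ip XY-2\ip{v_X}{v_Y}.
\]
Varying the energy in the direction $v_X$, with $X$ compactly supported, and taking the trace of $T$, we find
\begin{equation}\label{stress}
\int\ip T{\nabla X}=-2\int\ip\G{v_X},\qquad \tr T=2e+2\e^2(h^2-|F|^2)\ge2e-4\xi\sqrt e .
\end{equation}
The next lemma adapts Simon's monotonicity formula \cite{S1}.

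\begin{lemma}\label{mono}
For an admissible sequence put $\theta(s)=s^{-2}\int_{B_s(x)}e$. For small $\rho$ and $0<\sigma<\rho$,
\[
\theta(\sigma)^{1/2}\le(1+C\rho^2)\theta(\rho)^{1/2}+C\|\G\|_{L^2(B_\rho(x))}+C\rho^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $r=\dist(\cdot,x)$ and $\lambda=(\max(r,\sigma)^{-2}-\rho^{-2})_+$. Taking $X=\lambda r\nabla r$ in (\ref{stress}) gives
\[
2\theta(\sigma)-2\theta(\rho)+4\int_{B_\rho\setminus B_\sigma}\frac{|v_{\nabla r}|^2}{r^2}\le2\int\lambda r|\G||v_{\nabla r}|+4\int\lambda\xi\sqrt e+C\rho^2\theta(\rho).
\]
On the annulus, the first term on the right is absorbed at the cost of $\frac14\|\G\|^2$. On $B_\sigma$ it is at most $2\|\G\|\theta(\sigma)^{1/2}$. Let $\bar\theta=\sup_{[\sigma,\rho]}\theta$. H\"older's inequality gives $s^{-2}\int_{B_s}\xi\sqrt e\le Cs^{1/2}\theta(s)^{1/2}$, so a dyadic sum bounds the second term by $C\rho^{1/2}\bar\theta^{1/2}$. The same applies with any radius in $[\sigma,\rho]$ in place of $\sigma$. Hence
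\[
\bar\theta\le(1+C\rho^2)\theta(\rho)+C\|\G\|^2+C(\|\G\|+\rho^{1/2})\bar\theta^{1/2},
\]
which implies the lemma.
\end{proof}

\begin{lemma}\label{agmon}
For an admissible sequence, $\e$ small, and Lipschitz $w\ge0$ supported in a fixed compact set,
\[
\int we\le C\int_Kwe+C\e\int|\nabla w|e+C\e^2\int w|\G|^2 .
\]
\end{lemma}

\begin{proof}
Write $\G=(\G_1,\G_2)$ and $j=\ip{\nabla u}{iu}$. Then
\[
\e^2\Delta h+|u|^2h=|\nabla u|^2-\ip{\G_1}u,\qquad j=\e^2d^*F-\e\G_2,\qquad dj=\psi-|u|^2F,
\]
with $|\psi|\le|\nabla u|^2$. Pair the first equation with $w\e^2h$ and the second with $wj$, and add. Since $\e^4|\nabla h|^2+|j|^2=|u|^2|\nabla u|^2$, we obtain
\[
\int w|u|^2e\le\int w\,\e^2(|h|+|F|)\,e+C\e\int\big(|\nabla w|e+w|\G|\sqrt e\big).
\]
As $\e\xi\to0$, we have $\e^2(|h|+|F|)\le1-|u|^2+o(1)$. Off $K$ this is at most $\frac14+o(1)$, while $|u|^2\geq\frac34$. The result follows by absorption.
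\end{proof}

We recall that a smooth solution of $\G=0$ on $\R^2$ with $\e=1$ and finite energy has energy in $2\pi\mathbb Z$, and that $|u|\to1$ at infinity \cite[Chapter III]{JT}.

\begin{lemma}\label{slice}
Suppose that $\frac1{2\pi}e\,dV\to\mu$ along an admissible sequence. Then $\mu$ is the weight of an integral 2-varifold with mean curvature in $L^2_{loc}(\mu)$, and $\frac1{2\pi}T\,dV\to P\mu$, where $P$ is the projection onto the tangent plane. If $\G\to0$ in $L^2_{loc}$, the varifold is stationary and $K\to\operatorname{spt}\mu$ locally in the Hausdorff sense.
\end{lemma}

\begin{proof}
\emph{Step 1: density.} We may assume that $|\G|^2dV$ has a weak limit $\nu$. Lemma \ref{mono} gives $\mu(B_r)\le Cr^2$ locally. By Lemma \ref{agmon}, every point of $\operatorname{spt}\mu$ is a limit of core points. At a core point $\theta(\e)\ge c$, by the gradient bound. Lemma \ref{mono} therefore shows that $\mu$ has lower 2-density at least $c'>0$ at each limit of core points which is not an atom of $\nu$. This gives the Hausdorff convergence when $\nu=0$.

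In general $\mu$ is concentrated on a Lebesgue null set. So $\sqrt e\to0$ in $L^p_{loc}$ for $p<2$, and $\xi\sqrt e\to0$ in $L^1_{loc}$.

\emph{Step 2: rectifiability.} We follow \cite{AS}. By (\ref{stress}), any limit of $\frac1{2\pi}T\,dV$ has the form $P\mu$, where $P$ is symmetric, $P\le1$, $\tr P\ge2$, and
\[
\Big|\int\ip P{\nabla X}\,d\mu\Big|\le C\|X\|_{L^2(\mu)} .
\]
The left side vanishes if $\G\to0$. At $\mu$-almost every $x$, a limit $\mu'$ of the 2-dimensional rescalings of $\mu$ satisfies $\operatorname{div}(P(x)\mu')=0$. So $\mu'$ is invariant under translations in the range of $P(x)$. Since $\mu'(B_r)\ge cr^2$ for small $r$, this range has dimension at most two. Hence $P(x)$ is an orthogonal projection of rank two. Allard's rectifiability theorem \cite{A1} now shows that $\mu$ is rectifiable with tangent plane $P$.

\emph{Step 3: integrality.} Take a point at which $\mu$ has a tangent plane with multiplicity $\theta_0$, $P$ is approximately continuous, and $\nu$ has no atom. Rescale there and pass to a diagonal sequence. This gives an admissible sequence on a large ball in $\R^4$, with metrics tending to the Euclidean one, such that $\G\to0$ in $L^2$ and $\mu=\theta_0\mathcal H^2|_P$ for a fixed plane $P$. Write points as $(z,y)\in P^\perp\times P$, and let $v_\parallel=(v_{\partial_{y_1}},v_{\partial_{y_2}})$. By Step 2, $v_\parallel\to0$ in $L^2$.

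Let $\chi(z)$ be a cutoff equal to $1$ near $0$, and let $f(y)=\int\chi e\,dz$. Testing (\ref{stress}) with $\chi(z)\zeta(y)\partial_{y_i}$ gives $\nabla f=\operatorname{div}R+R'$ with $R,R'\to0$ in $L^1$. The average $f_\e(y)$ of $f$ over the disc $D_\e(y)$ satisfies an equation of the same kind, and tends weakly to $2\pi\theta_0$. By the weak $L^1$ Calder\'on-Zygmund estimate, $f_\e$ is locally the sum of a harmonic function and a function tending to zero both in measure and as a distribution. So $f_\e\to2\pi\theta_0$ in measure; compare \cite{A2}. By the maximal inequality, we can choose $y_n$ in the unit disc such that
\[
f_\e(y_n)\to2\pi\theta_0,\qquad \sup_{s\le1}s^{-2}\!\int_{D_s(y_n)}\!f\le C,\qquad\sup_{s\le1}s^{-2}\!\int_{|y-y_n|<s}\!\chi|v_\parallel|^2\to0 .
\]

Rescale by $1/\e$ about a sequence of core points with $|y-y_n|=O(\e)$. Up to gauge, a subsequence converges smoothly to a solution of $\G=0$ with $v_\parallel=0$. This is a nontrivial planar solution of finite energy, so it contributes a positive multiple of $2\pi$ to $\lim f_\e(y_n)$. Passing to subsequences, select such sequences $p_1,\dots,p_l$ with mutual distances $\gg\e$ until no further choice is possible. This takes at most $\theta_0$ steps.

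It remains to show that there is no other contribution. Let
\[
S_R=\{z\in\operatorname{spt}\chi,\ |y-y_n|\le\e,\ |z-z(p_i)|\ge R\e\text{ for all }i\}.
\]
The planar solutions have bounded cores. So there is $R_0$ such that, for each $R$ and large $n$, nearby core points satisfy
\[
\dist(\cdot,S_R)\ge\tfrac12\max\big((R-R_0)\e,\ |y-y_n|-\e\big).
\]
Apply Lemma \ref{agmon} with $w=\exp(-c\dist(\cdot,S_R)/\e)$, cut off at a fixed distance from $S_R$. For small $c$ the gradient term is absorbed. The maximal bound on $f$ then gives
\[
\e^{-2}\int_{S_R}e\le C\exp(-cR/4)+o(1).
\]
Letting $R\to\infty$, we conclude that $\theta_0$ is an integer.
\end{proof}

\section{The Limiting Flow}

\begin{proof}[Proof of Theorem \ref{main1}]
We work in the metric $\tilde g$. Put $\hat e=e+m^{-1}V'(1-|u|^2)$, which differs from $e$ by $O(\e)$ in $L^1_{loc}$. For a test function $\chi\ge0$, the variation of $e$ contributes $2\int\ip{\chi\G-v_{\nabla\chi}}{b}$ to $\frac d{dt}\int\chi e$. Lemma \ref{reduction} therefore gives
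\begin{equation}\label{local}
\frac d{dt}\int\chi\hat e=\int\hat e\,\partial_t\chi-2\int\Big(\frac\chi m|b|^2+\ip{v_{\nabla\chi}}b\Big)+2\int\frac\chi m\ip fb .
\end{equation}
By (\ref{bound}), $b$ is bounded in $L^2_{loc}$ in space-time. So the right side is locally bounded in $L^1(dt)$, and its last term tends to zero there. Helly's theorem and a diagonal argument give the limits $\mu_t$ for all $t>0$.

The form $\mathcal J=F+d\ip{\nabla u}{iu}=\psi+(1-|u|^2)F$ satisfies $|\mathcal J|\le e$ and
\begin{equation}\label{jac}
\partial_t\mathcal J=d\big(2\ip{\nabla u}{i\partial_tu}+(1-|u|^2)\partial_ta\big).
\end{equation}
The 1-form on the right is bounded by $C|b|\sqrt e$. Hence the vorticities are uniformly H\"older continuous in time, and the assertions on $\Gamma_t$ follow.

Fix $\chi$, an open set $\Omega'\Subset\Omega$ containing its spatial support, and $\delta>0$. Put
\[
I_n(t)=2\int\Big(\frac\chi m|b|^2+\ip{v_{\nabla\chi}}b\Big)+\delta\int_{\Omega'}\big(|b|^2+\e^{-1}|f|^2\big).
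\]
Since $|\nabla\chi|^2\le C\chi$, the first integral is bounded below. By Fatou's lemma, $\liminf I_n(t)$ is finite for almost every $t$. Along a subsequence realizing it, $b$ is bounded in $L^2(\Omega')$ and $f\to0$. That subsequence is admissible, and Lemma \ref{slice} applies to $\mu_t$ on $\Omega'$.

For $X\in C_c^1(\Omega')$, integration by parts shows that $\int V'\ip u{\nabla_Xu}=O(\e)$. Therefore (\ref{stress}), Lemma \ref{reduction} and the convergence of $T$ give
\begin{equation}\label{velocity}
2\int\ip b{v_X}\to-2\pi\int m\ip HX\,d\mu_t,\qquad 2|v_X|^2dV\to2\pi|X^\perp|^2\mu_t .
\end{equation}
Using $|b|^2\ge-2\ip b{v_X}-|v_X|^2$, we find
\[
\liminf\,2\int\frac\chi m|b|^2\ge2\pi\int\chi\Big(2\ip HX-\frac{|X|^2}m\Big)d\mu_t .
\]
Let $X$ approximate $mH$, and also apply (\ref{velocity}) to $\nabla\chi$. This yields
\[
\liminf I_n(t)\ge2\pi\int m\big(\chi|H|^2-\ip{\nabla\chi}H\big)\,d\mu_t .
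\]
Now integrate (\ref{local}), use Fatou's lemma, and let $\delta\to0$ to obtain (\ref{brakke}). For critical points $b=0$, and (\ref{velocity}) gives $H=0$.
\end{proof}

\section{Rigidity}

From now on we are in the symplectic setting, where $u=\alpha$ is a section of $E$. Taubes's connection satisfies $Du_0=0$ \cite{T1}. Consequently $D_A=\sum e_j\cdot\nabla_j$ on $S^+$, and $(\nabla^{0*}\nabla^0+\mathcal R)u_0=0$. It follows that $V=0$ in (\ref{alpha}), and that the error in (\ref{beta}) is $O(|\nabla\alpha|+|\beta|)$. It also follows that
\[
\int_M|\nabla_A\varphi|^2+\ip{\mathcal R\varphi}\varphi=\int_M|\nabla\alpha|^2+|\nabla\beta|^2+O(|\nabla\alpha||\beta|+|\beta|^2).
\]
Write $\ell=\frac1{2\pi}\int F\wedge\omega$. Since $\frac14(1-|\varphi|^2)^2+|\beta|^2\ge\e^4h^2+\frac12|\beta|^2$, formula (\ref{energy}) gives
\begin{equation}\label{lower}
\SW+2\pi\ell\ge(1-C\e^2)\int_Me-C\e^2 .
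\end{equation}
When $|\varphi|\leq C$ it also gives
\begin{equation}\label{upper}
\SW+2\pi\ell\le(1+C\e^2)\int_Me+C\int_M\big(|\nabla\beta|^2+\e^{-2}|\beta|^2\big)+C\e^2 .
\end{equation}

Throughout this section we consider critical points with
\begin{equation}\label{setting}
\e\to0,\qquad\SW\to0,\qquad\Gamma\to\Sigma,
\end{equation}
where $\Sigma$ is a regular embedded $J$-holomorphic curve. By (\ref{lower}) and $|\mathcal J|\le e$, we have $\frac1{2\pi}e\,dV\to\mathcal H^2|_\Sigma$. The equations give $|\G|\le C(|\nabla\beta|+|\beta|/\e)$. By Lemma \ref{pointwise}, the sequence is admissible and $\G\to0$ in $L^2$. We use the dimensionless quantities
\[
Z=(\e\nabla\varphi,\ \e^2F,\ \omega-\tau(\varphi)),\qquad Y=\e\FF,\qquad\kappa=\sup_M|Y| .
\]
Then $|Y|+|\beta|\le C|Z|\le C$. Our aim is to show that $\kappa=0$.

A \emph{blow-up} is a smooth limit, up to gauge, of rescalings by $1/\e$ about a sequence of points. A \emph{straight vortex} is the pullback to $\R^4$ of the planar vortex of degree one. We identify 2-forms with skew endomorphisms. If $P$ is the projection onto the axis of a straight vortex, there is a unique complex structure $I\in\Lambda^+$ with
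\begin{equation}\label{straight}
\nabla\alpha\circ I=i\nabla\alpha,\qquad F=hI(1-P),\qquad F^+=\tfrac12hI,\qquad T=eP .
\end{equation}
We then call the vortex $I$-holomorphic. By \cite{DHP}, a solution of $\G=0$ on $\R^4$ with $\e=1$ and
\[
0<\lim_{R\to\infty}\frac1{\pi R^2}\int_{B_R}e\le2\pi
\]
is a straight vortex.

\begin{lemma}\label{structure}
\begin{enumerate}
\item[(i)] $|Z|\le C\exp(-c\dist(\cdot,K)/\e)$, and $Z=0$ if $K=\emptyset$. For $p>0$ and $\rho\ge\e$ we have $\int_{B_\rho}|Z|^p\le C_p\e^2\rho^2$.
\item[(ii)] A blow-up has $\beta=0$. It is a straight vortex if its centres are within $O(\e)$ of $K$. If their distance from $K$ is $\gg\e$, it is the vacuum $Z=0$.
\item[(iii)] Rescale by $1/\rho$ about core points, where $\e\ll\rho\to0$. Along a subsequence, the limit in Lemma \ref{slice} is a plane through $0$ with multiplicity one.
\end{enumerate}
\end{lemma}

\begin{proof}
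Let $w=\exp(-c\dist(\cdot,x)/\e)$ with $c$ small. Pairing (\ref{beta}) with $w\beta$ gives $\int w(|\nabla\beta|^2+\e^{-2}|\beta|^2)\le C\e^2\int we$. With Lemma \ref{agmon}, this yields
\[
\int w|Z|^2\le C\int_Kw\le C\e^4\exp\big(-c\dist(x,K)/2\e\big).
\]
The pointwise estimate follows by interpolation with $\e|\nabla Z|\le C$. By Lemma \ref{mono}, $K\cap B_\rho$ is covered by $C(\rho/\e)^2$ balls of radius $\e$. So $B_\rho\cap\{\dist(\cdot,K)\le s\e\}$ has volume at most $Cs^4\e^2\rho^2$ for $s\ge1$, and (i) follows.

Since $\Sigma$ is smooth with multiplicity one and $\G\to0$, Lemma \ref{mono} gives $\limsup\theta(\sigma_n)\le2\pi^2$ for all centres and all $\sigma_n\to0$. Part (ii) now follows from (i), Lemma \ref{pointwise} and the quoted classification. The limit in (iii) is a stationary integral varifold containing $0$ with density ratios at most one. By monotonicity it is a plane.
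\end{proof}

We shall compare $J$ with other complex structures. Let $q\in M$ and $U\in SU(S^+_{0,q})$. Extend $U$ to a ball $B_{\rho_0}(q)$ of fixed radius by radial parallel transport for the diagonal connection. Then $|\nabla^kU|\le C_k|U-1|$ for $k\geq1$. We let $U$ act on $\Lambda^+$ by conjugation, so that $\tau(U\varphi)=U\tau(\varphi)$, and define
\[
Y^U=\Big(\e\sum e_j\cdot U\nabla_j\varphi,\ \sqrt2\big(\e^2F^+-\tfrac14U(\omega-\tau(\varphi))\big)\Big).
\]
This is linear in $Z$, with $Y^1=Y$ and $|Y^U-Y|\le C|U-1||Z|$. A straight vortex has $Y^U=0$ when it is $U\omega$-holomorphic.

Let $\D_U$ be the derivative of $Y^U$ with respect to $(\varphi,\e a)$. Apply the Weitzenb\"ock formula to $U\varphi$, with $U\omega$ in place of $\omega$. It shows that, for compactly supported variations, $\e^{-2}\int|Y^U|^2$ differs from $\SW$ by terms
\[
\int\ip{c_1\nabla\varphi}\varphi+\ip{c_2\varphi}\varphi+\ip F{c_3},
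\]
where the $c_i$ and their derivatives are $O(|U-1|)$. At a critical point we therefore have
\begin{equation}\label{adjoint}
|\D_U^*Y^U|\le C\e|U-1| .
\end{equation}
After rescaling by $1/\e$, the operator $\D_U^*$ has smoothly bounded coefficients and injective symbol. Thus if $Y^U/\delta$ is locally bounded on that scale and $\e|U-1|=o(\delta)$, a subsequence converges locally uniformly to a solution of $\D^*_UY=0$ on the blow-up.

On an $I$-holomorphic straight vortex with $I=U\omega$, identify $S^-$ with $\Lambda^{0,1}\otimes E$ so that the first component of $Y^U$ is $(\nabla\alpha+i\nabla\alpha\circ I)/\sqrt2$. For $\eta\in\Lambda^+$ orthogonal to $I$, put
\[
Y_\eta=\tfrac1{\sqrt2}\big(-i\nabla\alpha\circ\eta,\ h\eta\big).
\]

\begin{lemma}\label{liouville}
On this vortex, every solution of $\D_U^*Y=0$ with $|Y|\le C(1+|x|)^{1/2}$ is of the form $Y_\eta$. On the vacuum, every such solution is zero.
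\end{lemma}

\begin{proof}
Replacing $\varphi$ by $U\varphi$, we may take $U=1$. Use complex coordinates $z=x_1+ix_2$ and $y=x_3+ix_4$, with axis $\{z=0\}$. Put $\bar\partial_z=\nabla_1+i\nabla_2$ and $\partial_z=\nabla_1-i\nabla_2$, and similarly for $y$. For a variation $(\alpha',\beta',a')$, let $p_z=-i(a_1'+ia_2')$ and $p_y=-i(a'_3+ia'_4)$. In suitable unitary frames, the linearization together with one real gauge fixing equation is the operator
\[
\D=\begin{pmatrix}\Theta&\partial_y\\\bar\partial_y&\Theta^*\end{pmatrix},\qquad\Theta(\alpha',p)=(\bar\partial_z\alpha'+\alpha p,\ \partial_zp+\bar\alpha\alpha'),
\]
acting on $((\alpha',p_z),(\beta',p_y))$. Our solution, with zero gauge component, satisfies $\D^*Y=0$. We have
\[
\D\D^*=\operatorname{diag}(\Theta\Theta^*+\Delta_y,\ \Theta^*\Theta+\Delta_y),\qquad
\Theta\Theta^*=\operatorname{diag}(\nabla^*\nabla+h+|\alpha|^2,\ \Delta_z+|\alpha|^2).
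\]
So $\Theta\Theta^*\ge c>0$ on $L^2(\mathbb C)$. The operator $\Theta$ has complex index one \cite{T2}. Hence $\Theta^*\Theta\ge c$ on the complement of its kernel, which is spanned by the exponentially decaying element $k=(\partial_z\alpha,2h)$.

The coefficient of $(0,k)$ in $Y(\cdot,y)$ is harmonic in $y$ and grows sublinearly, so it is constant. Subtract this multiple of $(0,k)$, and let $w=\exp(-s\sqrt{1+|x|^2})$ with $s$ small. Then $wY\in L^2$. Both $\D^*(wY)$ and the fibrewise projection of $wY$ onto $(0,k)$ have norm at most $Cs\|wY\|$. The spectral gap forces $Y=0$.

The space of solutions therefore has real dimension at most two. In flat space $\D_U^*Y^U=0$ for every constant $U$, and differentiating in $U$ shows that the $Y_\eta$ are solutions. They fill this space. On the vacuum $\D\D^*=\Delta+1$, and the same weight argument applies.
\end{proof}

At $q\in K$, both $\e^2F^+$ and $W=\omega-\tau(\varphi)=(1-|\alpha|^2)\omega+O(\e)$ are bounded away from zero, by Lemma \ref{structure}. Choose $U_q$, as close to $1$ as possible, so that $U_qW$ is a positive multiple of $F^+$ at $q$. Put $I_q=U_q\omega$. Then
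\[
|U_q-1|\le C\kappa,\qquad|Y^{U_q}|\le C\kappa,
\]
and every blow-up at $q$ is holomorphic for $\lim I_q$. By (\ref{straight}) and the exponential decay, this has the following consequence.
\begin{itemize}
\item[$(*)$] Suppose that, on a scale $\rho\gg\e$, the functions $q\mapsto I_q(q)$ on $K$ converge locally uniformly to a continuous function $I_\infty$ on the limit surface. Then the tangent planes of that surface are $I_\infty$-complex.
\end{itemize}
Indeed, the limit of $T$ commutes with $I_\infty$.

\begin{lemma}\label{limit}
Let $0<\delta\to0$, and suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $U=1$, $\rho=1$, $\delta=\kappa$ and $\Sigma'=\Sigma$;
\item[(b)] $U=U_{q_0}$ for core points $q_0$, $\e\ll\rho\to0$, $\kappa\rho=o(\delta)$, and $\Sigma'$ is the plane of Lemma \ref{structure}(iii) at $q_0$.
\end{enumerate}
Put $I=U\omega$. Suppose that on the scale $\rho$, $Y^U/\delta$ is locally bounded, and the functions $q\mapsto(I_q-I)(q)/\delta$ on $K$ converge locally uniformly to a continuous function $\eta$ on $\Sigma'$. Then
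\begin{equation}\label{coker}
\int_{\Sigma'}\ip{\eta P}{\mathcal L_XI}=0
\end{equation}
for all compactly supported $X$, where $P$ is the tangent projection and, in case (b), $I$ denotes its constant limit. If $\eta=0$, then $Y^U/\delta\to0$ locally uniformly.
\end{lemma}

\begin{proof}
In both cases $\e\kappa=o(\delta)$ and $|U-1|\rho=o(\delta)$. Take a blow-up about points which stay bounded on the scale $\rho$. As $Y^U\to0$, it is the vacuum or an $I$-holomorphic straight vortex. By (\ref{adjoint}) and Lemma \ref{liouville}, the limit of $Y^U/\delta$ is respectively $0$ or some $Y_{\eta'}$.

At a core point $q$, the second component of $Y^U$ is an $O(\delta)$ multiple of $U_qW$ plus
\[
\tfrac{\sqrt2}4(U_q-U)W=\tfrac{\sqrt2}4(1-|\alpha|^2)(I_q-I)+O(\e\kappa).
\]
Taking components orthogonal to $I$, we see that $\eta'$ is the value of $\eta$ at the limiting point of $\Sigma'$. This proves the last assertion.

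Transfer $X$ to $M$ on the scale $\rho$, so that $|X|\le C\rho$ and $|\nabla X|\le C$. The variation $v=(\nabla_X\varphi,\e\iota_XF)$ changes $Z$ by its covariant Lie derivative, up to a curvature term $O(\e|X||\beta|)$. Hence
\[
\D_Uv=\nabla_XY^U+\mathcal B_XZ,
\]
where $\mathcal B_X$ is a bounded bundle map depending linearly on $X$ and $\nabla X$. Pair this with $Y^U$ and integrate. Use (\ref{adjoint}), $|v|\le C\rho|Z|/\e$, $|Y^U|^2\le C\delta^{3/2}|Z|^{1/2}$ and Lemma \ref{structure}(i). The result is
\begin{equation}\label{small}
\Big|\int\ip{Y^U}{\mathcal B_XZ}\Big|\le C\big(\delta^{3/2}+|U-1|\rho\big)\e^2\rho^2=o(\delta\e^2\rho^2).
\end{equation}

We evaluate the integrand on a blow-up, where $\beta=0$ and (\ref{straight}) holds. Write $N=\nabla X$, so that $\mathcal L_XI=\nabla_XI+IN-NI$. In case (b) the terms containing $X$ undifferentiated tend to zero. Differentiating the two components of $Y^U$ gives
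\[
\mathcal B_XZ=\Big(-\tfrac i{\sqrt2}\nabla\alpha\circ\mathcal L_XI,\ \ \sqrt2\,(FN+N^TF)^++\tfrac1{\sqrt2}h\nabla_XI\Big).
\]
The map $\eta$ anticommutes with $I$ and interchanges the axis with its complement, on which $\nabla\alpha$ is conformal. So the two components pair with those of $Y_\eta$ to give $\frac14|\nabla\alpha|^2$ and $\frac12h^2$ times $\ip{\eta P}{\mathcal L_XI}$, where endomorphisms carry the Hilbert-Schmidt product. Since $e=|\nabla\alpha|^2+2h^2$,
\[
\ip{Y_\eta}{\mathcal B_XZ}=\tfrac14\ip{\eta T}{\mathcal L_XI}.
\]

Extend $\eta$ continuously off $\Sigma'$. By compactness, for each fixed $R$,
\[
\delta^{-1}\ip{Y^U}{\mathcal B_XZ}=\tfrac14\e^2\ip{\eta T}{\mathcal L_XI}+o(1)
\]
uniformly on $\operatorname{spt}X\cap\{\dist(\cdot,K)\le R\e\}$. This set has volume $O(\e^2\rho^2)$. On the rest of $\operatorname{spt}X$, both main terms have integral $O(\exp(-cR)\e^2\rho^2)$ by Lemma \ref{structure}(i). Divide by $\e^2\rho^2$ and use (\ref{small}) and the convergence of $T$ in Lemma \ref{slice}. Letting $R\to\infty$ gives (\ref{coker}).
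\end{proof}

\begin{lemma}\label{rigid}
All but finitely many terms of a sequence of critical points satisfying (\ref{setting}) are monopoles.
\end{lemma}

\begin{proof}
Suppose that $\kappa>0$ along a subsequence. Then $K\ne\emptyset$. Define
\[
\Lambda_*=\max\Big\{\frac{|Y^{U_q}(x)|}{(\e+\dist(x,q))^{1/2}}:\ q\in K,\ x\in\bar B_{\rho_0}(q)\Big\}.
\]
Let $q,q'\in K$ be nearby points. At $q'$, the second component of $Y^{U_q}$ controls the angle between $U_qW$ and $U_{q'}W$. Since $W=(1-|\alpha|^2)\omega+O(\e)$ and $|U_q-U_{q'}|\le C\kappa$, we get
\begin{equation}\label{holder}
|I_q-I_{q'}|(q')\le C\Lambda_*(\e+\dist(q,q'))^{1/2}+C\e\kappa .
\end{equation}

We claim that $\Lambda_*\le C\kappa$. Otherwise $\Lambda_*/\kappa\to\infty$ along a subsequence. Let $(q_0,x_0)$ attain the maximum, and put
\[
U=U_{q_0},\qquad\rho=\e+\dist(x_0,q_0),\qquad\delta=|Y^U(x_0)|=\Lambda_*\rho^{1/2}.
\]
Since $\delta\le C\kappa$, we have $\rho\to0$. Also $\kappa\rho=o(\delta)$ and
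\begin{equation}\label{growth}
|Y^U(x)|\le\delta\big((\e+\dist(x,q_0))/\rho\big)^{1/2}.
\end{equation}

\underline{Case 1}. Suppose that $\rho=O(\e)$. The blow-up at $q_0$ is holomorphic for $I=\lim U\omega$. By (\ref{adjoint}), (\ref{growth}) and Lemma \ref{liouville}, $Y^U/\delta$ converges to some $Y_\eta$, and $\eta\ne0$ because $|Y^U(x_0)|=\delta$. But by the choice of $U_{q_0}$, the second component of the limit at the origin is parallel to $I$. This forces $\eta=0$, a contradiction.

\underline{Case 2}. Suppose that $\rho\gg\e$. On the scale $\rho$, the core converges to a plane $\Sigma'$. The fields $I_q-I_{q_0}$ have first derivatives $O(\kappa)$, so they vary by $o(\delta)$ on that scale. By (\ref{holder}) and the Arzel\`a-Ascoli argument, a subsequence of $(I_q-I_{q_0})/\delta$ converges locally uniformly to a continuous function $\eta$ on $\Sigma'$, with $|\eta(y)|\le C|y|^{1/2}$.

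We first show that $\delta\to0$. The $I_q$ converge to a continuous function $I_\infty$, and $\Sigma'$ is $I_\infty$-complex by $(*)$. Only two elements of $\Lambda^+$ are complex structures preserving a given plane, so $I_\infty$ is the constant $I=\lim I_{q_0}$. The blow-up at $x_0$ is therefore the vacuum or is $I$-holomorphic, and $\delta=|Y^U(x_0)|\to0$.

Now Lemma \ref{limit}(b) applies. The map $\eta\mapsto\eta P$ is an isomorphism from $I^\perp\subset\Lambda^+$ onto the antilinear maps from $\Sigma'$ to its complement. Since $\mathcal L_XI=I\nabla X-(\nabla X)I$, equation (\ref{coker}) is a weak Cauchy-Riemann equation for $\eta$. So $\eta$ is harmonic, and $|\eta(y)|\le C|y|^{1/2}$ gives $\eta=0$. Then $Y^U/\delta\to0$, contradicting $|Y^U(x_0)|=\delta$. The claim is proved.

By the claim and (\ref{holder}), a subsequence of $(I_q-J)/\kappa$ converges uniformly to a continuous function $\eta$ on $\Sigma$. By $(*)$, $I_q$ tends to $J$ or to $-J$ along each component of $\Sigma$. A $(-J)$-holomorphic straight vortex has $|\FF|^2=2e$, so the second alternative contradicts $\SW\to0$. Hence $Y=0$ on every blow-up, and $\kappa\to0$.

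Finally we apply Lemma \ref{limit}(a). The antilinear map $\eta P:T\Sigma\to N\Sigma$ is orthogonal to the normal part of every $\mathcal L_XJ$. As $\Sigma$ is regular, $\eta=0$. Therefore $Y/\kappa\to0$ uniformly, which contradicts the definition of $\kappa$.
\end{proof}

\section{Convergence}

In this section all integral cycles are dual to $c_1(E)$.

\begin{lemma}\label{gamma}
If $\e\to0$ and $\SW$ is bounded along a sequence of configurations, then a subsequence of the vorticities converges to an integral cycle $\Gamma$ with $2\pi\Exc(\Gamma)\le\liminf\SW$. Every integral cycle $\Gamma$ is the limit of the vorticities of a family with $\SW\to2\pi\Exc(\Gamma)$.
\end{lemma}

\begin{proof}
By \cite[Theorem 1.2]{PPS1}, both statements hold for pairs with $|u|\le1$, with $\int e$ and $\mathbf M$ in place of $\SW$ and $\Exc$. The restriction on $u$ is harmless. Replacing $u$ by $u/\max(1,|u|)$ lowers $e$ and changes $\ip{\nabla u}{iu}$ by at most $C\e e$, and one may then smooth. The first statement now follows from (\ref{lower}). For the second, take $\beta=0$ and use (\ref{upper}).
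\end{proof}

\begin{lemma}\label{trap}
Let $\mathcal K$ be a compact set of integral cycles with excess $e_0$. Suppose that $\Exc(\Gamma)>e_0$ for all integral cycles with $0<d(\Gamma,\mathcal K)\le d_0$, for some $d_0>0$. Consider solutions with $\e\to0$ whose initial data satisfy $d(\Gamma,\mathcal K)\to0$ and $\limsup\SW\le2\pi e_0$. Then their limits as $t\to\infty$ satisfy $d(\Gamma,\mathcal K)\to0$ and $\SW\to2\pi e_0$.
\end{lemma}

\begin{proof}
Suppose that $\sup_td(\Gamma(t),\mathcal K)$ does not tend to zero. By continuity in $t$, along a subsequence there are times at which this distance equals a fixed $d_1\in(0,d_0]$. The energy decreases along the flow. So Lemma \ref{gamma} gives an integral cycle at distance $d_1$ from $\mathcal K$ with excess at most $e_0$, which is impossible. The convergence of the energies follows from the same lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
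Suppose that there are counterexamples with $\delta\to0$ and $\e\to0$. As $\mathcal K$ is open and closed in the compact set $\mathcal M$, Lemma \ref{trap} applies with $e_0=0$. A subsequence of the limiting critical points then satisfies (\ref{setting}) for some $\Sigma\in\mathcal K$. By Lemma \ref{rigid} they are eventually monopoles, a contradiction. The last two assertions follow from Lemma \ref{gamma}.
\end{proof}

Inauen and Marchese \cite{IM}, extending White \cite{Wh}, proved that a closed embedded oriented strictly stable minimal surface is the unique minimizer of mass among homologous integral cycles in a flat neighbourhood. Weak and flat convergence agree for integral cycles of bounded mass. Hence Lemma \ref{trap} applies when $\mathcal K$ consists of one such surface.

\begin{proof}[Proof of Theorem \ref{main3}]
It suffices to argue along subsequences, so let $\mu_t,\Gamma_t$ be as in Theorem \ref{main1}. By (\ref{lower}), $\mu_t(M)\le|\Sigma_0|$, and the H\"older estimate from (\ref{jac}) holds up to $t=0$. So $\Gamma_t\to\Sigma_0$ as $t\to0$. As $\|\Gamma_t\|\le\mu_t$, also $\mu_t\to\mathcal H^2|_{\Sigma_0}$.

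On a compact time interval, let $\zeta$ be smooth, equal to $\frac12\dist(\cdot,\Sigma_t)^2$ near $\Sigma_t$, and positive elsewhere. At a point at small distance $r$ from $\Sigma_t$, let $P$ be any 2-plane and let $s$ be the trace over $P$ of the normal projection of $\Sigma_t$, extended by parallel transport. The terms linear in $r$ which contain the mean curvature cancel, and
\[
\partial_t\zeta-\tr_P\nabla^2\zeta\le-s+Crs+Cr^2 .
\]
Thus $\partial_t\zeta-\tr_P\nabla^2\zeta\le C\zeta$ everywhere. By (\ref{brakke}) and Gronwall's inequality, $\mu_t$ is supported in $\Sigma_t$. The constancy theorem and continuity in $t$ show that the integral cycle $\Gamma_t$ equals $\Sigma_t$. In particular $\mu_t\ge\mathcal H^2|_{\Sigma_t}$. Testing with normal vector fields shows that the normal part of $H$ is the mean curvature of $\Sigma_t$. So (\ref{brakke}) with $\chi=1$ gives $\mu_t(M)\le|\Sigma_t|$.

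By (\ref{upper}) and Lemma \ref{pointwise}(iii), along a subsequence $\limsup\SW(t)\le2\pi\Exc(\Sigma_t)$ for almost every $t$. A diagonal argument now gives times $t_n$ at which the hypotheses of Lemma \ref{trap} hold with $\mathcal K=\{\Sigma_\infty\}$. The limiting critical points therefore satisfy $\Gamma\to\Sigma_\infty$ and $\SW\to2\pi\Exc(\Sigma_\infty)$. If $\Sigma_\infty$ is not $J$-holomorphic, their energy is eventually positive. If it is, they are eventually monopoles by Lemma \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Take a product Lagrangian torus in a Darboux ball, with action-angle coordinates in which $\omega=\sum dx_i\wedge dy_i$ and the torus is $\Sigma=\{y=0\}$. Near $\Sigma$, the metric
\[
(1+|y|^2)^2|dx|^2+(1+|y|^2)^{-2}|dy|^2
\]
is compatible with $\omega$, and we extend it to a compatible metric on $M$. The graph $y=s(x)$ has area $\int(1+2|s|^2+\frac12|\nabla s|^2)\,dx$ to second order. So $\Sigma$ is a strictly stable minimal surface. It is null-homologous, and its excess is $|\Sigma|$.

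By Lemma \ref{trap}, there is $\delta>0$ such that, for all small $\e$, data with $\SW<2\pi|\Sigma|+\delta$ and $d(\Gamma,\Sigma)<\delta$ flow to critical points with energy between $\pi|\Sigma|$ and $3\pi|\Sigma|$. This set of data is open, and it is nonempty by Lemma \ref{gamma}. The limits are not monopoles. They are irreducible because $\SW(0,A)\ge c\e^{-2}$.
\end{proof}

\end{document}
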